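\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal C}
\newcommand{\Haus}{\mathcal H}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}

\title[A traveling salesman bound for critical sets]
{A sharp traveling salesman bound for \\ critical sets of harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $u$ is harmonic in $B_1\subset\R^n$, $n\ge3$, and that $|\nabla u|$ has doubling index $N$. We prove that all critical points of $u$ in $B_{1/2}$ lie on a single curve $\gamma$ with
$$|\gamma(t)-\gamma(t')|^{n-2}\le|t-t'|,\qquad 0\le t,t'\le C_nN^2.$$
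For $n=3$ this is a curve of length at most $CN^2$. We also prove that the Jones numbers of the critical set satisfy $\sum_Q\beta(Q)^p\ell(Q)^{n-2}\le C_{n,p}N^2$ for every $p>0$. Both bounds are optimal in $N$, and they strengthen the quadratic estimate for the Hausdorff measure of the critical set.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $n\ge3$, and $u$ is a real nonconstant harmonic function with bounded gradient in the unit ball $B_1\subset\R^n$. We study the geometry of
\[
 \C=\{x\in B_1:\nabla u(x)=0\}
\]
in terms of the doubling index
\[
 N=\log\frac{\sup_{B_1}|\nabla u|}{\sup_{B_{1/2}}|\nabla u|}.
\]
Our main result bounds the cost of visiting every critical point.

\begin{theorem}\label{thm:main}
There is a curve $\gamma:[0,C_nN^2]\to\R^n$ whose image contains $\C\cap B_{1/2}$ and which satisfies
\begin{equation}\label{eq:main}
 |\gamma(t)-\gamma(t')|^{n-2}\le|t-t'|\qquad\text{for all }t,t'.
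\end{equation}
In particular, if $n=3$, then $\C\cap B_{1/2}$ lies on a curve of length at most $CN^2$.
\end{theorem}

Cutting the parameter interval into pieces of length $r^{n-2}$, we cover $\C\cap B_{1/2}$ by at most $1+C_nN^2r^{2-n}$ sets of diameter at most $r$. Letting $r\to0$ gives
\begin{equation}\label{eq:lin}
 \Haus^{n-2}(\C\cap B_{1/2})\le C_nN^2 .
\end{equation}

Theorem~\ref{thm:main} is deduced from an estimate for the flatness of $\C$ at all locations and scales. For $E\subset\R^n$ and a half-open dyadic cube $Q$ of side $\ell(Q)$, define the Jones number
\[
 \beta_E(Q)=\frac1{\ell(Q)}\inf_L\sup_{x\in E\cap3Q}\dist(x,L),
\]
where $L$ runs over affine $(n-2)$-planes. We put $\beta_E(Q)=0$ if $E\cap3Q=\emptyset$.

\begin{theorem}\label{thm:beta}
Let $E=\C\cap B_{1/2}$. For every $p>0$,
\begin{equation}\label{eq:beta}
 \sum_{\ell(Q)\le1}\beta_E(Q)^p\,\ell(Q)^{n-2}\le C_{n,p}N^2 .
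\end{equation}
\end{theorem}

The power $N^2$ is optimal in both theorems. The function $e^{\sqrt2jx_3}\cos(jx_1)\cos(jx_2)$ has $N\approx j$, and its critical set is a lattice of parallel $(n-2)$-planes with spacing $\pi/j$. For large $j$ it makes \eqref{eq:lin} sharp, and the cubes of side about $10/j$ already contribute $c_{n,p}j^2$ to \eqref{eq:beta}.

The estimate \eqref{eq:lin} is the harmonic case of a conjecture of Lin \cite{Lin}, in the form given in \cite{LM18}. It was proved for polynomials by Hardt and Simon \cite{HS89}. Local finiteness of the measure is due to Hardt, M.~and T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHHN}. Following \cite{CNV15}, Naber and Valtorta \cite{NV17} obtained covering estimates of order $r^{2-n}$, with a constant exponential in the square of the frequency. Shen and Zhuge \cite{SZ} reached the bound $C_nN^2\log^2(N+2)$ for the measure. Foster, Greilhuber, Jiang and Wang \cite{FGJW} then removed the logarithm and proved \eqref{eq:lin}. The last two papers also weight the measure, by the vanishing order of $\nabla u$ and by its square respectively. We do not count multiplicities here.

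Theorems~\ref{thm:main} and~\ref{thm:beta} do not follow from estimates of the measure or of covering numbers. For instance, the four-corner Cantor set is covered by $C/r$ balls of radius $r$ for each $r<1$, but lies on no curve of finite length. Moreover, \eqref{eq:lin} ignores the lower-dimensional part of $\C$, and the number of components of that part is not controlled by $N$. In $\R^3$, the function $x_1^2-x_2^2+\delta\cosh(jx_1)\cos(jx_3)$ with $\delta=\delta(j)$ small has bounded doubling index and about $j/\pi$ isolated critical points in $B_{1/2}$; compare \cite{Koi}.

Sums like \eqref{eq:beta} come from the traveling salesman theorem of Jones \cite{Jones} and Okikiolu \cite{Oki}, where the exponent is $p=2$. See \cite{DS,AS} for higher-dimensional sets and \cite{BNV} for H\"older curves. For $p<2$ the sum can diverge even on a Lipschitz graph, so \eqref{eq:beta} says more than quantitative rectifiability. When $n\ge4$, one may ask whether the curve in Theorem~\ref{thm:main} can be replaced by a $1$-Lipschitz image of an $(n-2)$-dimensional cube of volume $C_nN^2$. We do not settle this question.

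Here is an outline of the proof. Section~\ref{sec:half} constructs a density of total mass $O(N^2)$ which has a definite integral over every two-dimensional plane through a deep approximate minimum of $|\nabla u|$. Section~\ref{sec:level} shows that, in most cubes of side $s\ll1/N$, depth of order $N\log(1/(Ns))$ is enough for this purpose. In Section~\ref{sec:poly} we approximate $\nabla u$ by polynomials of that degree. Outside few cubes, each critical point turns out to be close to a nearly flat sheet along which $|\nabla u|$ is very small. A cube with a large Jones number then contains two sheets, and so many planes through it carry two separated masses. In Section~\ref{sec:proof} we count such pairs plane by plane to prove Theorem~\ref{thm:beta}, and then build the curve.

Several ingredients are borrowed. Lemma~\ref{lem:FGJW} is the key inequality of \cite{FGJW}; its proof is reproduced for completeness. The combination of polynomial approximation with exponential decay of sublevel sets is taken from \cite{SZ}. The argument with faces of a cube in Lemma~\ref{lem:sheets} goes back to Vitushkin; see \cite{YC}. The stopping time in Lemma~\ref{lem:curve} is a corona construction in the manner of \cite{DS}, with degenerate cubes treated as in \cite{NVann}.

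We write $k=n-2$, $G=\nabla u$ and $g=|G|$. Constants $c,C$ depend only on $n$ unless indicated. If $\C$ meets $B_{1/2}$, then $N\ge c$, by Harnack's inequality for $\sup_{B_1}g-G\cdot e$ with $|e|=1$. After normalizing $u$ and replacing $N$ by $N+1$, we may therefore assume that
\begin{equation}\label{eq:standing}
 g\le1\ \text{ in }B_1,\qquad \sup_{B_{1/2}}g\ge e^{-N},\qquad N\ge1 .
\end{equation}
We use two known consequences of \eqref{eq:standing}. The first is
\begin{equation}\label{eq:sublevel}
 |\{x\in B_{3/4}:g(x)<e^{-t}\}|\le Ce^{-ct/N},\qquad t\ge0;
\end{equation}
see \cite{LM18}, \cite[Lemma~3.1]{SZ} or \cite[Section~3.1]{FGJW}. The second, obtained by truncating the expansion in spherical harmonics \cite[Section~4]{SZ}, is that for each $t\ge1$ there is a real polynomial map $P$ with
\begin{equation}\label{eq:approx}
 \deg P\le Ct\qquad\text{and}\qquad|P-G|\le e^{-t}\ \text{ in }B_{3/4}.
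\end{equation}

\section{Pointwise bounds for the half-Laplacian}\label{sec:half}

Only \eqref{eq:standing} is assumed in this section. Fix $0<\e\le1$; no constant will depend on $\e$. Choose $\chi\in C_c^\infty(B_{3/4})$ equal to one on $B_{7/10}$ and $\psi\in C_c^\infty(B_{2/3})$ equal to one on $B_{5/8}$, both with values in $[0,1]$. Set
\[
 W=(G,\e),\qquad w=\log|W|,\qquad S=W/|W|,\qquad f=\chi w .
\]
Since $\log g\le w\le1$, \eqref{eq:sublevel} gives $\|f\|_{L^q}\le C_qN$ for $1\le q<\infty$. Let $\Lambda=(-\Delta)^{1/2}$, so that
\begin{equation}\label{eq:kernel}
 -\Lambda f(x)=c_n\,\mathrm{p.v.}\int\frac{f(y)-f(x)}{|y-x|^{n+1}}\,dy,\qquad c_n>0 .
\end{equation}
For a matrix, $|\cdot|$ is the Hilbert--Schmidt norm and $\sigma_1\ge\sigma_2\ge\cdots$ are the singular values.

\begin{lemma}[\cite{FGJW}]\label{lem:FGJW}
Let $\lambda=A_0N-\Lambda f$ and $\mathcal E=\lambda^2-|\nabla S|^2$, where $A_0$ is a large dimensional constant. Then
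\begin{equation}\label{eq:pointwise}
 \lambda\ge0\quad\text{and}\quad\mathcal E\ge c\,\sigma_2(\nabla S)^2\qquad\text{in }B_{2/3},
\end{equation}
and
\begin{equation}\label{eq:mass}
 \int_{B_{5/8}}\lambda\le CN,\qquad\int_{B_{5/8}}\mathcal E\le CN^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in B_{2/3}$ and a unit vector $\omega$. The map $\zeta\mapsto W(x+\zeta\omega)$ is holomorphic and bounded by $C$ near a disk $|\zeta|\le\delta$, where $\delta=\delta_n<1/30$. Pick a unit vector $e\perp S(x)$ with $\partial_\omega S(x)=|\partial_\omega S(x)|e$, and let
\[
 h(\zeta)=W(x+\zeta\omega)\cdot(S(x)-ie).
\]
Let $U$ be the Poisson extension of $\varphi(t)=f(x+t\omega)$ to the upper half-plane. Then $\log|h|-U$ is subharmonic in the upper half-disk, is nonpositive on the diameter, and vanishes at $0$. At $\delta e^{i\vartheta}$ it is at most $C+|U(\delta e^{i\vartheta})|$, and $|U(\delta e^{i\vartheta})|\le C\|\varphi\|_{L^1}/\sin\vartheta$. Comparing with the Poisson integral in the disk of the odd extension of this majorant, we find
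\[
 \frac{d}{dy}\Big|_{y=0^+}\big(\log|h|-U\big)(iy)
 \le C\int_0^\pi\big(C+|U(\delta e^{i\vartheta})|\big)\sin\vartheta\,d\vartheta
 \le C(1+\|\varphi\|_{L^1}).
\]
The derivative of $\log|h(iy)|$ at $0$ is $|\partial_\omega S(x)|$. That of $U(iy)$ is the value at $x$ of the Fourier multiplier $-|\xi\cdot\omega|$ applied to $f$. Let $d\omega$ be the uniform probability measure on the sphere and $d_n=\int|\omega_1|\,d\omega$. Averaging and using H\"older's inequality with $\|f\|_{L^{n+1}}\le CN$, we get
\begin{equation}\label{eq:bernstein}
 \frac1{d_n}\int|\partial_\omega S(x)|\,d\omega
 \le-\Lambda f(x)+C+C\int\frac{|f(y)|}{|y-x|^{n-1}}\,dy\le\lambda(x).
\end{equation}

If $\nabla S(x)\ne0$, rotate coordinates so that $|\partial_\omega S|^2=|\nabla S|^2\sum a_i\omega_i^2$ at $x$, where $a_i=\sigma_i(\nabla S)^2/|\nabla S|^2$. Since $\sum a_i=1$,
\[
 \sum_ia_i\omega_i^2-\Big(\sum_ia_i|\omega_i|\Big)^2=\sum_{i<j}a_ia_j(|\omega_i|-|\omega_j|)^2 .
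\]
Hence $(\sum a_i\omega_i^2)^{1/2}\ge\sum a_i|\omega_i|+\frac12a_1a_2(|\omega_1|-|\omega_2|)^2$. As $a_1\ge1/n$, the left side of \eqref{eq:bernstein} is at least $(1+ca_2)|\nabla S|$. This proves \eqref{eq:pointwise}.

The first bound in \eqref{eq:mass} follows from $|\int\psi\Lambda f|=|\int f\Lambda\psi|\le CN$. Since $W$ is harmonic, $|\nabla S|^2=|\nabla w|^2+\Delta w$. Therefore
\[
 \int\psi\mathcal E=\int\psi\,(A_0^2N^2-2A_0N\Lambda f-\Delta f)+\int\psi\,(|\Lambda f|^2-|\nabla f|^2).
\]
The first integral on the right is at most $CN^2$. The second is a constant multiple of
\[
 \iint\widehat\psi(\xi'-\xi)\,(|\xi||\xi'|-\xi\cdot\xi')\,\widehat f(\xi)\overline{\widehat f(\xi')}\,d\xi\,d\xi' .
\]
Because $0\le|\xi||\xi'|-\xi\cdot\xi'\le\frac12|\xi-\xi'|^2$, Young's inequality bounds it by $C\|f\|_{L^2}^2\le CN^2$.
\end{proof}

Let $\Theta_t$ be the Poisson kernel of the half-space $\R^{n+1}_+$.

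\begin{corollary}\label{cor:basic}
There is $c_1>0$ such that the set $D=\{x\in B_{5/8}:|\nabla w|\le c_1\lambda\}$ satisfies
\begin{equation}\label{eq:D}
 \int_D\lambda^2\le CN^2 .
\end{equation}
In addition,
\begin{gather}
 \int_{B_{1/2}}(|w|+|\nabla w|)\le CN,\label{eq:W11}\\
 f\le\Theta_t*f+CNt\quad\text{in }B_{9/16},\qquad0<t\le1 .\label{eq:submean}
\end{gather}
\end{corollary}

\begin{proof}
The Hessian of $u$ is symmetric and trace free, so $|\nabla W|\le C\sigma_2(\nabla W)$. In the orthogonal decomposition $\nabla W/|W|=\nabla S+S\otimes\nabla w$, the last term has rank at most one. By Weyl's inequalities, $\sigma_2(\nabla W)/|W|$ is bounded both by $\sigma_1(\nabla S)$ and by $\sigma_2(\nabla S)+|\nabla w|$. Thus
\[
 |\nabla w|\le C|\nabla S|\qquad\text{and}\qquad|\nabla S|\le C\big(\sigma_2(\nabla S)+|\nabla w|\big).
\]
The first inequality gives $|\nabla w|\le C\lambda$, and hence \eqref{eq:W11}. The second gives $\lambda^2=\mathcal E+|\nabla S|^2\le C(\mathcal E+|\nabla w|^2)$. For small $c_1$ we obtain $\lambda^2\le C\mathcal E$ on $D$, and \eqref{eq:D} follows.

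For $z\in B_{9/16}$ and $0<t\le1$, the function $(1-\psi)\Theta_t(z-\cdot)$ is bounded in $H^1(\R^n)$. Also $\Lambda f\le A_0N$ on the support of $\psi$. So $\Theta_t*\Lambda f(z)\le A_0N+C\|f\|_{L^2}\le CN$. Integrating $\partial_t\Theta_t*f=-\Theta_t*\Lambda f$ yields \eqref{eq:submean}.
\end{proof}

The next lemma locates mass of $\lambda^2\mathbf 1_D$ on a plane. Its conclusion does not deteriorate with the local doubling index.

\begin{lemma}\label{lem:minimum}
There are $\e_0,c_0,c_*\in(0,1)$ with the following property. Let $B_\rho(x)\subset B_{9/16}$, and suppose that $w\ge w(x)-\e_0$ in $B_\rho(x)$. Suppose also that
\begin{equation}\label{eq:rise}
 \sup_{B_t(x)}w>w(x)+1\qquad\text{for some }t\le\frac{c_0\rho^{n+1}}{N+|w(x)|}.
\end{equation}
Then every affine two-dimensional plane $\Pi$ through $x$ satisfies
\[
 \int_{\Pi\cap B_\rho(x)\cap D}\lambda^2\,d\Haus^2\ge c_* .
\]
\end{lemma}

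\begin{proof}
Write $\e_0=\theta^2$ with $\theta\le1/4$, and take $c_0\le1/2$. Constants below are independent of $\theta$ and $c_0$. Decrease $t$ until the maximum of $w$ on $\overline{B_t(x)}$ equals $w(x)+1$, and let $z_*$ be a maximum point. The function $\phi=f-f(x)+\theta^2$ is nonnegative in $B_\rho(x)$, and
\begin{equation}\label{eq:tail}
 \int_{|y-x|\ge\rho}\frac{|\phi(y)|}{|y-x|^{n+1}}\,dy\le\frac{C(N+|w(x)|)}{\rho^{n+1}}\le\frac{Cc_0}t .
\end{equation}
Put
\[
 I=t\int_{B_\rho(x)}\frac{\phi(y)}{(t+|y-x|)^{n+1}}\,dy .
\]
By \eqref{eq:submean} at $z_*$ and \eqref{eq:tail}, we have $1\le\phi(z_*)\le CI+Cc_0$. So $I\ge c$ if $c_0$ is small.

In $B_t(x)$ the quantity $|W|$ is comparable to $|W(x)|$. Interior estimates give $|\nabla^2\phi|\le Ct^{-2}$ in $B_{t/2}(x)$. Since $\phi\ge0$ and $\phi(x)=\theta^2$, Taylor's formula with step $\theta t$ shows that $|\nabla\phi(x)|\le C\theta/t$. Hence
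\begin{equation}\label{eq:smallgrad}
 |\nabla w|\le C\theta/t\quad\text{and}\quad\phi\le C\theta^2\qquad\text{in }B_{2\theta t}(x).
\end{equation}

Let $z\in B_{\theta t}(x)$, and evaluate \eqref{eq:kernel} at $z$ with $\phi$ in place of $f$. The region $|y-z|<\theta t$ contributes at least $-C\theta/t$, by the Hessian bound. On its complement, the term $-\phi(z)$ contributes at least $-C\theta/t$, by \eqref{eq:smallgrad}. For the term $\phi(y)$ we use \eqref{eq:tail} outside $B_\rho(x)$. Inside $B_\rho(x)$ we use $\phi\ge0$ and $|y-z|\le t+|y-x|$, noting that $B_{\theta t}(z)$ accounts for at most $C\theta$ of $I$. Altogether,
\[
 \lambda(z)\ge\frac{c_nI-C\theta-Cc_0}t\ge\frac ct
\]
for small $\theta$ and $c_0$. In view of \eqref{eq:smallgrad}, a further decrease of $\theta$ gives $B_{\theta t}(x)\subset D$. Integrating $\lambda^2$ over $\Pi\cap B_{\theta t}(x)$ finishes the proof.
\end{proof}

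\section{Level set estimates}\label{sec:level}

We first fix the geometric constants. A linear two-dimensional plane $\Pi$ is \emph{$\alpha$-transversal} to a $k$-plane $L$ if $\dist(v,\Pi)\ge\alpha|v|$ for all vectors $v$ parallel to $L$. By compactness of the Grassmannian, there are $\alpha=\alpha_n\in(0,1)$ and a finite family $\mathcal F$ of such planes $\Pi$ in which any two $k$-planes have a common $\alpha$-transversal. For a cube $Q$ with center $x_Q$, put
\[
 B_Q=B_{M\ell(Q)}(x_Q),\qquad M=100\sqrt n/\alpha .
\]

In this section and the next, $s$ is a power of $1/2$, and $\mathcal Q_s$ is the family of dyadic cubes of side $s$ for which $3Q$ meets $\C\cap B_{1/2}$. Set
\begin{equation}\label{eq:parameters}
 K=\frac1{Ns},\qquad T=C_0N\log K,\qquad\eta=K^{-1/2}.
\end{equation}
Here $C_0\ge1$ is chosen so that the right side of \eqref{eq:sublevel} is at most $CK^{-3}$ for $t=T$. We assume $K\ge K_0$, where $K_0$ is a large dimensional constant which is fixed last. Then $s\le\eta^2$, $N\le T\le s^{-2}$, and $2B_Q\subset B_{9/16}$ for $Q\in\mathcal Q_s$.

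Call $Q\in\mathcal Q_s$ \emph{shallow} if it contains a point where $g\ge e^{-T}$. By the choice of $C_0$,
\begin{equation}\label{eq:deep}
 s^k\,\#\{Q\in\mathcal Q_s:Q\text{ is not shallow}\}\le Cs^{-2}K^{-3}=CN^2K^{-1}.
\end{equation}
Near a shallow cube we can pass to any fixed power of $s$ while losing only a constant factor in the depth $T$. This is why no factor $\log N$ appears in our estimates.

\begin{lemma}\label{lem:shallow}
Let $Q$ be shallow and $x\in B_Q$. Then
\begin{equation}\label{eq:growth}
 \sup_{B_r(x)}\log g\ge-CT\,\frac{\log r}{\log s},\qquad0<r\le s .
\end{equation}
Moreover, $x$ belongs to a closed axis-parallel cube of side $s^2$ on whose edges $w\ge-C_1T$, where $C_1$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $h(r)$ be the mean of $g^2$ over $B_r(x)$. It is a power series in $r^2$ with nonnegative coefficients, so $\log h$ is a convex function of $\log r$. We have $h(1/4)\le1$, and $h(2Ms)\ge ce^{-2T}$ because $g^2$ is subharmonic and $Q$ is shallow. For $r\le s$, convexity gives
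\[
 \log h(r)\ge\frac{\log(4r)}{\log(8Ms)}\log h(2Ms),
\]
which implies \eqref{eq:growth}.

Take $r=2\sqrt n\,s^2$. By \eqref{eq:growth}, the function $z\mapsto u(x+2rz)/(2r)$ satisfies \eqref{eq:standing} with $CT$ in place of $N$. Applying \eqref{eq:W11} to it, with the same $\e$, we get
\[
 \int_{B_r(x)}(|w|+s^2|\nabla w|)\le CTs^{2n}.
\]
On a segment $J$ of length $s^2$ we have $\sup_J|w|\le\int_J(s^{-2}|w|+|\nabla w|)$. Sum this over the edges of $a+[0,s^2]^n$ and average over $a\in x-[0,s^2]^n$. The average is at most $CT$, so some $a$ gives the required cube.
\end{proof}

\section{Polynomial approximation and flat sheets}\label{sec:poly}

Two facts from real algebraic geometry are needed.

\begin{lemma}[Wongkew's inequality \cite{Won}]\label{lem:wongkew}
Let $Z\subset\R^m$ be the common zero set of real polynomials of degree at most $d$, with $\dim Z\le m-j$. Then the $r$-neighborhood of $Z\cap B_1$ has volume at most $C_m\sum_{i=j}^m(dr)^i$.
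\end{lemma}

\begin{lemma}[Effective quantifier elimination {\cite[Chapter~14]{BPR}}]\label{lem:QE}
Let $Z\subset\R^m$ be defined by three polynomial inequalities of degree at most $d$, where $d\ge2$. Then each coordinate projection of $Z$ is described by sign conditions on at most $d^{C_m}$ polynomials of degree at most $d^{C_m}$. In particular, after increasing $C_m$, its boundary lies in the zero set of one nonzero polynomial of degree at most $d^{C_m}$.
\end{lemma}

For $\Pi\in\mathcal F$ and $y\in\Pi^\perp$, define a measure by
\[
 \mu_{\Pi,y}(U)=\int_{U\cap D\cap(\Pi+y)}\lambda^2\,d\Haus^2 .
\]
By \eqref{eq:D} and Fubini's theorem,
\begin{equation}\label{eq:fubini}
 \int_{\Pi^\perp}\mu_{\Pi,y}(\R^n)\,dy\le CN^2 .
\end{equation}
We show that, on most planes, there is mass near every point where $w$ is very negative.

\begin{lemma}\label{lem:slices}
There is a dimensional constant $A>C_1+2$ with the following property. For each shallow $Q$ and each $\Pi\in\mathcal F$ there is a Borel set $Y^*\subset\Pi^\perp$, with $|Y^*|\le Cs^n$, such that
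\[
 \mu_{\Pi,y}\big(B_{5s^2}(z)\big)\ge c_*
\]
whenever $y\notin Y^*$, $z\in(\Pi+y)\cap\frac12B_Q$ and $w(z)\le-AT$.
\end{lemma}

\begin{proof}
Put $r=s^2$ and cover $\frac12B_Q$ by $Cs^{-n}$ balls $B_r(x_0)$ centered in it. It suffices to treat $z$ in one such ball, with an exceptional set of measure at most $s^{2n}$. Use orthonormal coordinates $(x',y)\in\Pi\times\Pi^\perp$ centered at $x_0$, and let
\[
 H(a,y)=\min_{|x'|\le a}w(x',y),\qquad\Omega=\{(a,y):r<a<2r,\ |y|<r\}.
\]

For each $\tau\in\{2^jAT:j\ge0\}$, take $P$ from \eqref{eq:approx} with $t=3\tau$. Define $H_\tau$ like $H$, with $P$ in place of $G$. For $a\le3r$ and $|y|\le2r$,
\begin{equation}\label{eq:HH}
 |e^{H_\tau}-e^H|\le e^{-3\tau}.
\end{equation}
Consider the $O(\tau)$ sets
\[
 \{H_\tau\le h\},\qquad h\in\tfrac{\e_0}4\mathbb Z\cap[-2\tau-1,0].
\]
Each is a projection of the set defined by $a\ge0$, $|x'|^2\le a^2$ and $|P|^2+\e^2\le e^{2h}$. By Lemma~\ref{lem:QE}, all their boundaries lie in the zero set $Z_\tau$ of a nonzero polynomial of degree at most $\tau^{b_0}$, with $b_0=b_0(n)$. Let
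\[
 \rho_\tau=(s/\tau)^b,\qquad b=b_0+2n+2 .
\]
Call a point of $\Omega$ exceptional if it is within $2\rho_\tau$ of $Z_\tau$ for some $\tau$. By Lemma~\ref{lem:wongkew}, such points have total measure at most $C\sum_\tau\tau^{b_0}\rho_\tau\le s^{2n+2}$, provided $A$ is large. So for all $|y|<r$ outside a Borel set of measure at most $s^{2n}$, some $(a,y)\in\Omega$ is not exceptional.

Fix such a pair, and suppose that $w(z)\le-AT$ at a point $z=(z',y)\in B_r(x_0)$. Then $H(a,y)\le-AT$. Since $\e>0$, there is one $\tau$ with $-2\tau<H(a,y)\le-\tau$. Let $x=(x',y)$ attain the minimum $H(a,y)$. We check the hypotheses of Lemma~\ref{lem:minimum} at $x$, with $\rho=\rho_\tau$.

For large $A$, \eqref{eq:HH} gives $|H_\tau-H|\le\e_0/4$ at $(a,y)$. Hence one of the chosen levels satisfies $w(x)-\e_0/2\le h<H_\tau(a,y)$. The ball of radius $2\rho$ about $(a,y)$ misses $Z_\tau$, so $H_\tau>h$ throughout it. By \eqref{eq:HH} again, $H\ge w(x)-\e_0$ there. If $(x'',y'')\in B_\rho(x)$, it follows that
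\[
 w(x'',y'')\ge H(a+\rho,y'')\ge w(x)-\e_0 .
\]

Next let $t=(s/\tau)^{b(n+1)+2}$. Since $N+|w(x)|\le3\tau$, this radius is admissible in \eqref{eq:rise} for large $A$. As $x\in B_Q$ and $T\le s^{-2}$, \eqref{eq:growth} gives
\[
 \sup_{B_t(x)}w\ge-CT\Big(1+\frac{\log\tau}{\log(1/s)}\Big)\ge-CT\Big(3+\log\frac\tau T\Big)>1-\tau\ge w(x)+1,
\]
where we used that $\tau/T\ge A$ is large. Lemma~\ref{lem:minimum} now applies, and $B_\rho(x)\subset B_{5r}(z)$.
\end{proof}

Fix this value of $A$. The next lemma supplies many points to which Lemma~\ref{lem:slices} applies.

\begin{lemma}\label{lem:sheets}
Assume that $\e\le e^{-2AT}$. There is a family $\mathcal G_s\subset\mathcal Q_s$ of shallow cubes with
\begin{equation}\label{eq:counts}
 s^k\,\#(\mathcal Q_s\setminus\mathcal G_s)\le CN^2K^{-1/2}\log^3K,\qquad s^k\,\#\mathcal G_s\le CN^2\log^2K,
\end{equation}
and with the following property. For each $Q\in\mathcal G_s$ and $x\in\C\cap3Q$ there are a point $z$ with $|z-x|\le\sqrt n\,s^2$ and an affine $k$-plane $L$ through $z$ such that, if $\Pi\in\mathcal F$ is $\alpha$-transversal to $L$ and $\xi\in L\cap\frac14B_Q$, then some $\xi^*\in(\xi+\Pi)\cap\frac12B_Q$ satisfies
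\begin{equation}\label{eq:sheet}
 |\xi^*-\xi|\le C_2\eta s\qquad\text{and}\qquad w(\xi^*)\le-AT .
\end{equation}
Here $C_2$ depends only on $n$.
\end{lemma}

\begin{proof}
Take $P$ from \eqref{eq:approx} with $t=3AT$. Let $F(x)=|P(x)|^2-a\cdot x$, where $|a|\le e^{-6AT}$, and let $\delta\in[e^{-4AT},2e^{-4AT}]$. Inside $B_{3/4}$ we then have
\begin{equation}\label{eq:sandwich}
 \C\subset\{F<\delta\}\subset\{w\le-AT\}.
\end{equation}
For $I\subset\{1,\dots,n\}$, put
\[
 \Sigma_I=\{x\in\R^n:\partial_iF(x)=0\text{ for all }i\in I\}.
\]
By Sard's theorem we can choose $a$ so that $0$ is a regular value of $(\partial_iF)_{i\in I}$ for every nonempty $I$. Each $\Sigma_I$ is then empty or a closed submanifold of codimension $|I|$.

When $|I|=2$, let $\pi^I(x)$ be the matrix of the orthogonal projection onto the normal space of $\Sigma_I$ at $x$. Its entries are quotients of polynomials of degree at most $CT$. The denominator is the Gram determinant of the two vectors $\nabla\partial_iF$, $i\in I$, and does not vanish on $\Sigma_I$. Using Sard's theorem again, choose $\delta$ to be a regular value of $F$ on all these manifolds. Choose also a set $V$ of at most $C/\eta$ common regular values of the functions $\pi^I_{lm}:\Sigma_I\to\R$, which meets every subinterval of $[-1,1]$ of length $\eta$. Let $Z$ be the union of the sets
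\[
 \Sigma_I\ \ (|I|=3),\qquad\Sigma_I\cap\{F=\delta\}\ \ (|I|=2),\qquad\Sigma_I\cap\{\pi^I_{lm}=v\}\ \ (|I|=2,\ v\in V).
\]
These are $O(1/\eta)$ algebraic sets of dimension at most $n-3$, each defined by polynomials of degree at most $CT$.

Define $\mathcal G_s$ to be the family of shallow cubes with $B_Q\cap Z=\emptyset$. Note that $Ts=C_0K^{-1}\log K\le C_0$. By Lemma~\ref{lem:wongkew}, the cubes $Q\in\mathcal Q_s$ for which $B_Q$ meets $Z$ have total volume at most $C\eta^{-1}(Ts)^3$. Multiplying by $s^{-2}=N^2K^2$ and adding \eqref{eq:deep} gives the first bound in \eqref{eq:counts}.

Let $Q\in\mathcal G_s$ and $x\in\C\cap3Q$. Consider the cube of side $s^2$ given by Lemma~\ref{lem:shallow}. By \eqref{eq:sandwich} and $A>C_1$, it meets $\{F<\delta\}$ but its edges do not. Among its closed faces meeting $\{F<\delta\}$, including the cube itself, take one of least dimension. The minimum of $F$ on this face is attained at a relative interior point $z$. Thus $F(z)<\delta$ and $z\in\Sigma_I$, where $I$ lists the directions of the face. We have $|I|\ge2$, and $|I|\ge3$ would give $z\in Z$. So $|I|=2$. In particular, every cube of $\mathcal G_s$ is within $Cs$ of some $\Sigma_I$ with $|I|=2$. The second bound in \eqref{eq:counts} follows from Lemma~\ref{lem:wongkew}.

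Let $\Gamma$ be the component of $\Sigma_I\cap B_Q$ containing $z$, and let $L=z+T_z\Gamma$. Since $\Gamma$ is connected and misses $Z$,
\[
 F<\delta\quad\text{and}\quad|\pi^I-\pi^I(z)|\le n\eta\qquad\text{on }\Gamma .
\]
Let $\Pi$ and $\xi$ be as in the statement. For small $\eta$, at each point of $\Gamma$ there is a unique tangent vector $v$ with $v-(\xi-z)\in\Pi$. It depends smoothly on the point, and $|v-(\xi-z)|\le C_2\eta s$. The integral curve $\zeta(t)$ of $v$ starting at $z$ therefore satisfies
\[
 \zeta(t)-z-t(\xi-z)\in\Pi,\qquad|\zeta(t)-z-t(\xi-z)|\le C_2\eta s
\]
as long as it exists and $0\le t\le1$. For large $K_0$ it stays in $\frac12B_Q$. Since $\Gamma$ is relatively closed in $B_Q$, it exists up to $t=1$. The point $\xi^*=\zeta(1)$ satisfies \eqref{eq:sheet}, by \eqref{eq:sandwich}.
\end{proof}

\section{The flatness estimate and the curve}\label{sec:proof}

We first prove Theorem~\ref{thm:beta}. A geometric lemma then converts it into Theorem~\ref{thm:main}.

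\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Write $\beta=\beta_E$, and note that $\beta\le3\sqrt n$. The cubes with $\ell(Q)>1/(K_0N)$ contribute at most $C_p\sum s^{-2}\le C_pN^2$, the sum being over their side lengths. It remains to estimate the contribution of any finite set of scales $s\le1/(K_0N)$. Fix $\e$ so small that Lemma~\ref{lem:sheets} applies at all of these scales.

Let $C_3=100(C_2+n)$. By \eqref{eq:counts}, the cubes in $\mathcal Q_s\setminus\mathcal G_s$, together with the cubes in $\mathcal G_s$ for which $\beta(Q)\le C_3\eta$, contribute at most
\[
 C_pN^2\big(K^{-1/2}\log^3K+K^{-p/2}\log^2K\big).
\]
The values of $K$ lie in a geometric sequence, so these terms add up to at most $C_pN^2$. Let $\mathcal B$ be the finite family of the remaining cubes.

\emph{Step 1: each cube in $\mathcal B$ produces pairs of masses.}
Let $Q\in\mathcal B$ have side $s$. Pick $x_1\in E\cap3Q$, and let $z_1,L_1$ be given by Lemma~\ref{lem:sheets}. By the definition of $\beta(Q)$, some $x_2\in E\cap3Q$ has $\dist(x_2,L_1)\ge\frac34\beta(Q)s$. Let $z_2,L_2$ correspond to $x_2$. Then $\dist(z_2,L_1)\ge\frac12\beta(Q)s$. Since $\dist(\cdot,L_1)$ is convex, the set
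\[
 \Xi=\{\xi\in L_2\cap B_s(z_2):\dist(\xi,L_1)\ge\tfrac12\beta(Q)s\}
\]
contains at least one of any two points of this disk that are symmetric about $z_2$. Hence $\Haus^k(\Xi)\ge cs^k$.

Choose $\Pi_Q\in\mathcal F$ which is $\alpha$-transversal to both $L_1$ and $L_2$. Let $Y_Q$ be the orthogonal projection of $\Xi$ to $\Pi_Q^\perp$, with the set $Y^*$ of Lemma~\ref{lem:slices} removed. For large $K_0$,
\begin{equation}\label{eq:YQ}
 |Y_Q|\ge c\alpha^ks^k-Cs^n\ge cs^k .
\end{equation}
For $y\in Y_Q$, the plane $\Pi_Q+y$ meets $\Xi$ at a point $\xi_2$ and $L_1$ at a point $\xi_1$. By transversality, $|\xi_1-z_1|\le\alpha^{-1}|\xi_2-z_1|$. Both points therefore lie in $\frac14B_Q$, by the choice of $M$. Lemmas~\ref{lem:sheets} and~\ref{lem:slices} give $\xi_1^*,\xi_2^*\in(\Pi_Q+y)\cap\frac12B_Q$ with
\begin{equation}\label{eq:pair}
 |\xi_1^*-\xi_2^*|\ge\tfrac13\beta(Q)s,\qquad\mu_{\Pi_Q,y}\big(B_{5s^2}(\xi_i^*)\big)\ge c_*\quad(i=1,2).
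\end{equation}

\emph{Step 2: counting on one plane.}
Fix $\Pi\in\mathcal F$ and $y\in\Pi^\perp$, and let $\mathcal B(\Pi,y)$ consist of the $Q\in\mathcal B$ with $\Pi_Q=\Pi$ and $y\in Y_Q$. We claim that
\begin{equation}\label{eq:plane}
 \sum_{Q\in\mathcal B(\Pi,y)}\beta(Q)^p\le C_p\,\mu_{\Pi,y}(\R^n).
\end{equation}
Go through the balls in \eqref{eq:pair}, for $Q\in\mathcal B(\Pi,y)$, in order of increasing radius. Keep a ball if it is disjoint from those already kept, and let $X$ be the set of centers of the kept balls. Then $\#X\le\mu_{\Pi,y}(\R^n)/c_*$, and each $\xi_i^*$ is within $10\ell(Q)^2$ of $X$. So for each $Q\in\mathcal B(\Pi,y)$ there are $a_1,a_2\in X\cap B_Q$ whose distance $d$ satisfies
\[
 \tfrac14\beta(Q)\ell(Q)\le d\le2M\ell(Q).
\]

Order $X$ so that each new point is as far as possible from the set of its predecessors. Let $r(a)$ be that distance, with $r=\infty$ for the first point. Then $r$ is nonincreasing along the order, and every point of $X$ is at distance less than $d/3$ from $\{r\ge d/3\}$. Choose $a_1',a_2'\in\{r\ge d/3\}$ with $|a_i'-a_i|<d/3$. They are distinct, and $|a_1'-a_2'|\le2d$. The later of the two, call it $a$, satisfies $d/3\le r(a)\le2d$. Consequently
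\[
 a\in2B_Q,\qquad\ell(Q)\ge\frac{r(a)}{4M},\qquad\beta(Q)\le\frac{12\,r(a)}{\ell(Q)} .
\]
Assign $Q$ to $a$. A given $a$ receives at most $C$ cubes of each size. Summing a geometric series, the cubes assigned to it have $\sum\beta(Q)^p\le C_p$. This proves \eqref{eq:plane}.

Finally, \eqref{eq:YQ}, \eqref{eq:plane} and \eqref{eq:fubini} give
\[
 \sum_{Q\in\mathcal B}\beta(Q)^p\ell(Q)^k\le C\sum_{\Pi\in\mathcal F}\int_{\Pi^\perp}\sum_{Q\in\mathcal B(\Pi,y)}\beta(Q)^p\,dy\le C_pN^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:curve}
Let $E\subset B_{1/2}$ be any set with $V=\sum_{\ell(Q)\le1}\beta_E(Q)\ell(Q)^k<\infty$. Then $E$ lies on a curve $\gamma:[0,C(1+V)]\to\R^n$ satisfying \eqref{eq:main}.
\end{lemma}

\begin{proof}
The numbers $\beta=\beta_E$ do not increase when $E$ is replaced by a subset. By the Arzel\`a--Ascoli theorem, applied along increasing finite sets with union dense in $E$, we may assume that $E$ is finite. Let $\theta$ be a small power of $1/2$ and let $\kappa>0$ be small depending on $\theta$. Both will depend only on $n$.

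If $E$ meets $Q$, choose a plane realizing $\beta(Q)$ and let $\pi_Q$ be the orthogonal projection onto its direction. Call $Q$ \emph{thin} if $E\cap3Q$ lies within $\theta\ell(Q)$ of an affine $(k-1)$-plane. If $Q$ is not thin, then $E\cap3Q$ contains $k+1$ points, each at distance more than $\theta\ell(Q)$ from the affine span of the previous ones. Comparing the planes of $Q$ and of its dyadic parent $\widehat Q$ with the span of these points, we get
\begin{equation}\label{eq:tilt}
 |\pi_Q-\pi_{\widehat Q}|\le C_\theta\big(\beta(Q)+\beta(\widehat Q)\big).
\end{equation}

\emph{Step 1: a tree of cubes.}
The roots are the unit dyadic cubes meeting $E$. A cube of the tree containing only one point of $E$ has no successors. Let $R$ be any other cube of the tree. For $x\in E\cap R$, let $Q(x)$ be the largest dyadic cube $Q$ with $x\in Q\subset R$ such that
\[
 Q\text{ is thin}\qquad\text{or}\qquad\sum_{Q\subset Q'\subset R}\beta(Q')>\kappa .
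\]
It exists because small cubes are thin. We now select points $x_1,x_2,\dots$ and successors of $R$. At step $i$, among the points of $E\cap R$ not yet covered by successors, choose $x_i$ for which $Q_i=Q(x_i)$ is largest. Add as successors all dyadic subcubes of $R$ of side $\theta\ell(Q_i)$ that contain an uncovered point of $E\cap3Q_i$. The successors are disjoint and eventually cover $E\cap R$. The point $x_i$ lies in a successor of side $\theta\ell(Q_i)$. Since $E$ is finite, so is the tree.

Let $i<j$. Then $x_j\notin3Q_i$, so $|x_i-x_j|\ge\ell(Q_i)\ge\ell(Q_j)$. Let $Q$ be the smallest dyadic cube containing $Q_i$ with $x_j\in3Q$. We have $Q_i\subsetneq Q\subset R$ and $\ell(Q)\le2|x_i-x_j|$. None of the cubes from $Q$ to $R$ is thin, and their Jones numbers add up to at most $\kappa$. Thus $|\pi_Q-\pi_R|\le2C_\theta\kappa$ by \eqref{eq:tilt}, and $x_i,x_j$ are within $\kappa\ell(Q)$ of the plane of $Q$. For small $\kappa$ it follows that
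\begin{equation}\label{eq:cone}
 |\pi_Rx_i-\pi_Rx_j|\ge\tfrac12|x_i-x_j|.
\end{equation}
Hence the $k$-dimensional balls with centers $\pi_Rx_i$ and radii $\ell(Q_i)/4$ are disjoint. For each dyadic $Q\subset R$ we deduce
\begin{equation}\label{eq:packing}
 \sum_{i:\,Q_i\subset Q}\ell(Q_i)^k\le C\ell(Q)^k,
\end{equation}
with $C$ independent of $\theta$.

\emph{Step 2: the size of the tree.}
Call $\ell(Q)^k$ the mass of a cube $Q$. A thin $Q_i$ produces at most $C\theta^{1-k}$ successors, of total mass at most $C\theta\ell(Q_i)^k$. By \eqref{eq:packing} we can fix $\theta$ so that all such successors of $R$ have total mass at most $\frac12\ell(R)^k$. Any other $Q_i$ produces mass at most $C_\theta\ell(Q_i)^k$. The stopping rule and \eqref{eq:packing} give
\[
 \kappa\sum_{Q_i\text{ not thin}}\ell(Q_i)^k\le\sum_i\ell(Q_i)^k\sum_{Q_i\subset Q\subset R}\beta(Q)\le C\sum_{Q\in\mathcal T(R)}\beta(Q)\ell(Q)^k,
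\]
where $\mathcal T(R)$ is the family of dyadic subcubes of $R$ containing some $Q_i$. A cube $Q\in\mathcal T(R)$ strictly contains a successor of $R$, so $R$ is the smallest cube of the tree containing $Q$. The families $\mathcal T(R)$ are therefore disjoint. The total mass $\mathcal M$ of the tree thus satisfies $\mathcal M\le2^n+\frac12\mathcal M+CV$, and so $\mathcal M\le C(1+V)$.

\emph{Step 3: the parametrization.}
There is a $1/k$-H\"older Peano curve from $[0,1]$ onto $[0,1]^k$. Rescaling it and using \eqref{eq:cone}, we find for each $R$ with successors times $t_i\in[0,\ell(R)^k]$ such that
\[
 |x_i-x_j|^k\le C|t_i-t_j|.
\]
We build intervals $I_R$, starting from the bottom of the tree. If $E\cap R=\{x\}$, then $I_R$ is a single point, marked $x$. Otherwise cut $[0,\ell(R)^k]$ at each $t_i$, and insert there the intervals $I_{R'}$ of the successors $R'$ added at step $i$. Each is inserted with a gap of length $\ell(R')^k$ on both sides. Finally line up the intervals of the roots, with unit gaps. The result is an interval of length at most $C\mathcal M$ in which each $x\in E$ has a position $t(x)$.

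We claim that $|x-x'|^k\le C|t(x)-t(x')|$. This is clear if $x$ and $x'$ lie in different roots. Otherwise, if $x\ne x'$, they lie in different successors $R',R''$ of some $R$, added at steps $i$ and $j$. Then $|x-x_i|\le C\ell(R')$ and $|x'-x_j|\le C\ell(R'')$, so
\[
 |x-x'|^k\le C\big(|t_i-t_j|+\ell(R')^k+\ell(R'')^k\big)\le C|t(x)-t(x')|.
\]
The map $t(x)\mapsto x$ is thus $1/k$-H\"older. Extend it to the whole interval, coordinate by coordinate, using McShane's theorem. Rescaling time by a constant gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\C\cap B_{1/2}$ is empty, take a constant curve. Otherwise $N\ge c$. Theorem~\ref{thm:beta} with $p=1$ shows that Lemma~\ref{lem:curve} applies to $E=\C\cap B_{1/2}$, with $1+V\le C_nN^2$.
\end{proof}

\end{document}
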